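\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\title[Acyclicity for semisimple characters]{Acyclicity of Coefficient Systems\\ Attached to Semisimple Characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{thm*}{Theorem}
\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\val}{val}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Rep}{\mathcal{R}}
\newcommand{\Hk}{\mathcal{H}}
\newcommand{\Ap}{\mathcal{A}}
\newcommand{\Sy}{\mathcal{S}}
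\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\begin{abstract}
We attach a coefficient system on the building to every semisimple character of $\GL_m(D)$, or of an inner form of a classical group in odd residue characteristic, and we prove that it is acyclic. This resolves every smooth representation over a $\Z[1/p,\mu_{p^\infty}]$-algebra, with no tameness or admissibility assumption. For complex representations the resolution stays in the Bernstein block and has the least possible length. For simple types of $\GL(N)$ it is a subdivision of the complex of Broussous and Schneider.
\end{abstract}
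\maketitle

\section{Introduction}

Let $F$ be a non-Archimedean local field of residue characteristic $p$. Let $G$ be an inner form of a general linear group over $F$ or, if $p$ is odd, a symplectic, special orthogonal or unitary group, quaternionic forms included. We extend the coefficient systems of Broussous and Schneider \cite{BS} from the simple characters of $\GL_N(F)$ to all semisimple characters of $G$, and we show that the resulting chain complexes resolve all smooth representations of $G$.

Resolutions on the Bruhat--Tits building go back to Schneider and Stuhler \cite{SS93,SS97}, whose coefficients are spaces of vectors fixed by congruence subgroups. Broussous and Schneider replaced these spaces by much smaller isotypic spaces coming from the theory of Bushnell and Kutzko \cite{BK93}. They conjectured that their complex is exact for the complex representations in the Bernstein block of a simple type of $\GL_N(F)$, and proved it for the discrete series. Navarro \cite{Nav} proved it for all admissible representations in such a block.

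For tamely ramified groups, Dat and Fintzen \cite{DF} have built systems of idempotents from Yu's characters, to which the acyclicity theorem of Meyer and Solleveld \cite{MS} applies. They assume that $p$ is odd and is not a torsion prime, and they treat the wild inertia parameters whose centralizer is a Levi subgroup. These are shown to account for all representations when $p$ does not divide the order of the Weyl group, which for $\GL_N$ means $p>N$. Without tameness, Helm, Kurinczuk, Skodlerack and Stevens \cite{HKSS} have decomposed the category of smooth representations of our groups $G$ according to \emph{endo-parameters}, that is, intertwining classes of semisimple characters. We write $\V=\bigoplus_\ft\V_\ft$ for the corresponding decomposition of a representation.

Let $\theta$ be a semisimple character of endo-parameter $\ft$. To each cell $\sigma$ of a fixed subdivision of the building $X$ we attach an idempotent $\eps_\sigma$. It is the sum of the idempotents of those conjugates of transfers of $\theta$ that are located at $\sigma$. Let $C_\bullet(\V)$ be the chain complex of $X$ with coefficients in $\sigma\mapsto\eps_\sigma\V$. For a Levi subgroup $M$, let $\rk M$ be the split rank of its center minus that of the center of $G$.

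\begin{thm*}
Let $R$ be a commutative $\Z[1/p,\mu_{p^\infty}]$-algebra and let $\V$ be any smooth $R$-representation of $G$.
\begin{enumerate}[label=\rm(\roman*)]
\item The complex $C_\bullet(\V)$ is a resolution of $\V_\ft$.
\item If $C_q(\V)\neq0$, then $\V_U\neq 0$ for a parabolic subgroup $MU$ with $\rk M\geq q$.
\item Suppose that $R=\C$ and that $\V=\V_\ft\neq0$ lies in the Bernstein block of a supercuspidal pair $(M,\pi)$. Then $C_\bullet(\V)$ lies in the same block and has length exactly $\rk M$. If $\V$ has a central character $\chi$, the resolution is projective in the category of representations with central character $\chi$. If $\V$ is irreducible, it has no shorter projective resolution in that category.
\end{enumerate}
\end{thm*}

Summing over $\ft$ resolves every smooth representation. When $G=\GL_N(F)$ and $\theta$ is simple, $C_\bullet(\V)$ is a subdivision of the complex of \cite{BS}, so the theorem contains the resolution of \cite{Nav} (Corollary \ref{cor:BS}).

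Our proof does not compute multiplicities, as \cite{BS} and \cite{Nav} do. It rests on the identity $\eps_\upsilon\eps_\sigma=\eps_\upsilon\eps_{\sigma\cdot\upsilon}$, where $\sigma\cdot\upsilon$ is the cell that one enters on leaving $\sigma$ in the direction of $\upsilon$. The point is to establish this identity in the wild case, where the building of the centralizer of $\beta$ need not lie in the buildings of the centralizers of its approximations. We do so by choosing the approximations once for a whole apartment.

Several ideas are borrowed. Subdividing the building and summing idempotents that are equal or orthogonal is the method of \cite{DF}. The deduction of acyclicity in \S\,\ref{sec:acyclic} is a variant of the theorem of \cite{MS}, and we prove it in full. It uses their alternating sums of idempotents, a grouping of faces as in \cite{BKV}, and the idea from \cite{BS} of applying an idempotent to the whole complex. The wall-crossing argument of \S\,\ref{sec:length} is modeled on \cite{HL} (compare \cite{Dat}), and its application to Bernstein blocks follows the pattern of the theory of covers \cite{BK98}.

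We do not treat classical groups with $p=2$ or other wild groups, for which no comparable theory of characters is available. For supercuspidal $\V$ our resolution has length zero, so a version for all reductive groups would contain the compact induction conjecture (see \cite{JW}). We also do not examine whether the $\eps_\sigma$ depend on the choice of $\theta$ in $\ft$; the theorem holds for every choice.

Notation is fixed in \S\,\ref{sec:notation}. In \S\,\ref{sec:types} we study how semisimple characters vary on the building, and in \S\,\ref{sec:coeff} we define the coefficient systems and compare them with those of \cite{BS}. Part (i) of the theorem is proved in \S\,\ref{sec:acyclic}, and parts (ii) and (iii) in \S\,\ref{sec:length}.

\section{Notation}\label{sec:notation}

\subsection{} Let $D$ be a central division algebra over $F$, let $V$ be a finite-dimensional right $D$-vector space, and let $A=\End_DV$, of dimension $N^2$ over $F$. The group $G$ is of one of two kinds.
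\begin{enumerate}[label=(\Roman*)]
\item $G=A^\times$, and $p$ is arbitrary.
\item $p$ is odd, $V$ carries a non-degenerate hermitian or skew-hermitian form relative to an involution of $D$, and $G$ is the group of rational points of the identity component of the isometry group. We leave out the split $\mathrm{SO}(2)$, which falls under (I).
\end{enumerate}
In case (II), tori and parabolic subgroups are taken over the subfield of $F$ fixed by the involution.

\subsection{} We identify the reduced building $X$ of $G$ with the set of $\fo_D$-lattice functions in $V$, taken up to translation in case (I) and self-dual in case (II) \cite{BL,BrSt,Sk13}. Lattice functions are normalized by $\Lambda(s+1)=\Lambda(s)\mathfrak p_F$. For $x\in X$, represented by $\Lambda_x$, and $s\in\mathbb R$, we put
\[
\fa_{x,s}=\{a\in A: a\Lambda_x(t)\subseteq\Lambda_x(t+s)\text{ for all }t\},\qquad \fa_{x,s+}=\bigcup_{s'>s}\fa_{x,s'},\qquad G^0_x=G\cap\fa_{x,0}^\times .
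\]
A compact subgroup of $G$ fixes $x$ if and only if it is contained in $G_x^0$. We call $x$ \emph{rational} if it comes from a lattice sequence.

\subsection{} Put $\delta=1/(2\cdot N!)$. Two points $x,y$ belong to the same \emph{cell} if $\fa_{x,s}=\fa_{y,s}$ and $\fa_{x,s+}=\fa_{y,s+}$ for all $s\in\delta\Z$. Each cell lies in a facet of $X$. On an apartment there are a $D$-basis of $V$ and rational affine functions $x_i$ such that $\fa_{x,s}$ is defined by the inequalities $\val(a_{ij})\geq s+x_j-x_i$. So the cells of the apartment are the relatively open polytopes cut out by the hyperplanes $x_i-x_j=c$ with $c\in\delta\Z$, which we call \emph{walls}. Rational points are dense in every cell, and there are finitely many $G$-orbits of cells.

We write $\sigma\leq\tau$ if $\sigma$ is a face of $\tau$. In that case
\begin{equation}\label{eq:semicont}
\fa_{\sigma,s+}\subseteq\fa_{\tau,s+}\subseteq\fa_{\tau,s}\subseteq\fa_{\sigma,s}\qquad(s\in\delta\Z).
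\end{equation}
In particular $G^0_\tau\subseteq G^0_\sigma$, and $G_\tau^0$ fixes the closure $\overline\tau$ pointwise.

For cells $\sigma,\upsilon$ and points $x\in\sigma$, $y\in\upsilon$, let $\sigma\cdot\upsilon$ be the cell containing $x+t(y-x)$ for small $t>0$. Its position relative to a wall is that of $\sigma$ if the wall does not contain $\sigma$, and that of $\upsilon$ otherwise. So it does not depend on $x$ and $y$. We have $\sigma\leq\sigma\cdot\upsilon$. In any apartment containing $\sigma$ and $\upsilon$, the affine span of $\sigma\cdot\upsilon$ contains $\upsilon$; hence $\dim\sigma\cdot\upsilon\geq\dim\upsilon$.

\subsection{} Let $R_0=\Z[1/p,\mu_{p^\infty}]\subset\C$ and let $R$ be a commutative $R_0$-algebra. We denote by $\Rep_R(G)$ the category of smooth $R$-representations, and by $\Hk_R(G)$ the algebra of compactly supported locally constant $R$-valued distributions on $G$. All identities between idempotents below are proved in $\Hk_{R_0}(G)$, and so hold over $R$. For $R=\C$, we write $\Rep^\fs(G)$ for the Bernstein block of an inertial class $\fs$ \cite{Ber}, and $\Rep_\chi(G)$ for the category of representations with central character $\chi$.

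\section{Results from the theory of semisimple characters}\label{sec:types}

\subsection{} We fix a semisimple stratum $[\Lambda,n,0,\beta]$ in $A$ and a semisimple character $\theta$ attached to it, with values in $\mu_{p^\infty}$. In case (II) both are self-dual and $\theta$ is restricted to $G$. We allow $\beta=0$, in which case $\theta$ is trivial. The algebra $E=F[\beta]$ is a product of fields $E_i$, and $V=\bigoplus V^i$ accordingly. Let $G_\beta$ be the centralizer of $\beta$ in $G$, and let $X_\beta\subseteq X$ be the set of points $x$ such that $\Lambda_x$ is a direct sum of $\fo_{E_i}$-lattice functions in the $V^i$.

Each rational $x\in X_\beta$ gives a semisimple stratum $[\Lambda_x,n_x,0,\beta]$ and two orders $\fh_x\subseteq\fj_x$ in $A$, whose definition is recalled in \S\,\ref{ss:orders}. We put
\[
\fh^1_x=\fh_x\cap\fa_{x,0+},\qquad H_x=G\cap(1+\fh_x^1),\qquad K_x=G\cap\fj_x^\times\subseteq G_x^0 .
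\]
These are the groups usually written $H^1(\beta,\Lambda_x)$ and $J(\beta,\Lambda_x)$. Let $\theta_x$ be the transfer of $\theta$ to $H_x$. We use the following known facts.
\begin{enumerate}[label=(T\arabic*)]
\item The set $X_\beta$ is the image of the enlarged building of $G_\beta$ under an affine equivariant map. Thus any two of its points lie in one of its apartments, $G_\beta\cap G_x^0$ is transitive on its apartments through $x$, and $G_\beta\backslash X_\beta$ is compact. An apartment $\Ap$ of $X_\beta$ has the form $x+X_*(S)\otimes\mathbb R$ for a split torus $S\subseteq G_\beta$, and lies in the apartment of $X$ attached to a maximal split torus containing $S$. The weight spaces $V_k$ of $S$ split $\Lambda_x$, and $\Lambda_{x+v}(s)=\bigoplus_k\Lambda_x(s-\langle k,v\rangle)\cap V_k$.
\item The group $K_x$ contains $G_\beta\cap G_x^0$ and normalizes $(H_x,\theta_x)$. Conjugation by $b\in G_\beta$ carries $(K_x,H_x,\theta_x)$ to $(K_{bx},H_{bx},\theta_{bx})$.
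\item For $g\in G$, the characters $\theta_y$ and $\theta_x(g^{-1}\,\cdot\,g)$ agree on $H_y\cap gH_xg^{-1}$ if and only if $g\in K_yG_\beta K_x$. In particular $\theta_x$ and $\theta_y$ agree on $H_x\cap H_y$.
\end{enumerate}
For (T1) see \cite{BL,BrSt,Sk13}. For (T2) and (T3) see \cite[\S\,3]{St05} and \cite[\S\S\,5--6]{Sk22} in case (I), and \cite[\S\,2 and Theorem C]{KS} and \cite[\S\,6]{Sk20} in case (II). It follows from (T2) and (T3) that
\begin{equation}\label{eq:K}
\text{the intertwining of $\theta_x$ in $G_x^0$ is $K_x$.}
\end{equation}

\subsection{}\label{ss:orders} The orders depend only on the stratum in $A$, so the hermitian form plays no role in this paragraph. Suppose first that $D=F$. If $\beta=0$, then $\fh_x=\fj_x=\fa_{x,0}$. If $\beta\neq0$, the normalized critical exponent $k_F(\beta)=k_0(\beta,\Lambda)/e(\Lambda)<0$ depends neither on $\Lambda$ nor on $V$ (\cite[\S\,3.1]{St05}, \cite[\S\,8.1]{KSS}). Put $r=-k_F(\beta)$. By \cite[Proposition 3.4]{St05} there is an \emph{approximation} of $\beta$ at $x$. This is an element $\gamma\in\bigoplus\End_FV^i$ with $\beta-\gamma\in\fa_{x,-r}$, which defines a semisimple stratum on $\Lambda_x$, and which is either zero or satisfies $-k_F(\gamma)>r$. If $B$ is the centralizer of $\beta$ in $A$, then for any approximation $\gamma$ we have \cite[\S\,3.2]{St05}
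\begin{equation}\label{eq:rec}
\fh_x(\beta)=(B\cap\fa_{x,0})+(\fh_x(\gamma)\cap\fa_{x,(r/2)+}),\qquad
\fj_x(\beta)=(B\cap\fa_{x,0})+(\fj_x(\gamma)\cap\fa_{x,r/2}).
\end{equation}

In general, let $F'$ be a maximal unramified subfield of $D$, and put $A'=A\otimes_FF'=\End_{F'}V$ and $\fa'_{x,s}=\fa_{x,s}\otimes\fo_{F'}$. Then $\beta\otimes1$ defines semisimple strata in $A'$, and $\fh_x$ and $\fj_x$ are the intersections with $A$ of the orders of these strata \cite[\S\S\,4--5]{Sk22}.

\begin{lem}\label{lem:formula}
Let $\Ap$ be an apartment of $X_\beta$, and let $1_k\in A$ be the projections onto the weight spaces $V_k$. There are subalgebras $B_0,\dots,B_t$ of $A'$ containing all the $1_k$, and numbers $0=s_0<\dots<s_t$ in $\delta\Z$, such that for all rational $x\in\Ap$
\[
\fh_x^1=A\cap\sum_i(B_i\cap\fa'_{x,s_i+}),\qquad \fj_x=A\cap\sum_i(B_i\cap\fa'_{x,s_i}).
\]
\end{lem}

\begin{proof}
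After extending scalars we may assume that $D=F$. We then use only that the $V_k$ are $E$-submodules that split the $\Lambda_x$, and that on each $V_k$ the various $\Lambda_x$ are translates of one another. We may assume that $\beta\neq0$.

Refine $V=\bigoplus V_k$ to a decomposition into simple $E$-modules $W$ that splits one $\Lambda_x$, and hence all of them. Identify each $W$ with some $E_i$. Then $\Lambda_x\cap W$ is a translate of the standard lattice function of $E_i$.

Now consider $\beta$ acting on $\bigoplus_iE_i$, with the sum of the standard lattice functions. This is a lattice sequence whose period divides $N!$, so $r/2\in\delta\Z$. Choose an approximation $\gamma=\bigoplus\gamma_i$ on this space, with $\gamma_i\in\End_FE_i$, and let $\gamma$ act on $V$ by $\gamma_i$ on each $W$ identified with $E_i$. For every rational $x\in\Ap$, we have $\beta-\gamma\in\fa_{x,-r}$ and $\Lambda_x$ is an $\fo_{F[\gamma]}$-lattice function, because both properties are checked on each $W$ and are invariant under translation. The number $k_F(\gamma)$ is unchanged. So $\gamma$ is an approximation of $\beta$ at every rational point of $\Ap$, and it commutes with the $1_k$.

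Repeating this with $\gamma$ in place of $\beta$, we obtain elements $\beta=\gamma^{(0)},\gamma^{(1)},\dots,\gamma^{(t)}=0$ that commute with the $1_k$. Let $B_i$ be the centralizer of $\gamma^{(i)}$, and put $s_i=-k_F(\gamma^{(i-1)})/2$ for $i\geq1$. Since the $s_i$ increase, the formulas follow from \eqref{eq:rec} by the modular law.
\end{proof}

\subsection{}\label{ss:lines} Let $\Ap$ and $S$ be as in (T1), and let $v\in X_*(S)\otimes\mathbb Q$. Write $A=A^-\oplus A^0\oplus A^+$ according to the sign of $\langle k-l,v\rangle$ on $1_kA1_l$. Put $M=G\cap A^0$, $U=G\cap(1+A^+)$ and $U^-=G\cap(1+A^-)$, so that $MU$ and $MU^-$ are opposite parabolic subgroups. There is $a\in S$, central in $M$, that translates $\Ap$ by a positive multiple of $v$. Conjugation by $a^{-1}$ contracts $U$.

\begin{lem}\label{lem:groups}
\begin{enumerate}[label=\rm(\roman*)]
\item The set $X_\beta$ is a union of closed cells, and $(K_x,H_x,\theta_x)$ depends only on the cell $\sigma$ of $x$. Writing it $(K_\sigma,H_\sigma,\theta_\sigma)$, we have $H_\sigma\subseteq H_\tau$ whenever $\sigma\leq\tau\subseteq X_\beta$.
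\item Let $x\in\Ap$ be rational. Then $H_x=(H_x\cap U)(H_x\cap M)(H_x\cap U^-)$, and $\theta_x$ is trivial on $H_x\cap U$ and $H_x\cap U^-$. As $t\in\mathbb Q$ increases, $H_{x+tv}\cap U$ increases and $H_{x+tv}\cap U^-$ decreases, while $H_{x+tv}\cap M$ and $K_{x+tv}\cap M$ are constant.
\item If $x+tv$ lies in the cell of $x$ for all $t$ near $0$, then $K_x=(H_x\cap U)(K_x\cap M)(H_x\cap U^-)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\varpi_i$ be a uniformizer of $E_i$ and $e_i$ its ramification index over $F$, and view $E_i$ in $A$ as acting by zero on $V^j$ for $j\neq i$. Then $x\in X_\beta$ if and only if $\fo_{E_i}\subseteq\fa_{x,0}$ and $\varpi_i^{\pm1}\in\fa_{x,\pm1/e_i}$ for all $i$. Since $1/e_i\in\delta\Z$, the first assertion follows from \eqref{eq:semicont}. The others follow from \eqref{eq:semicont}, (T3) and Lemma \ref{lem:formula}, applied to an apartment containing the two points to be compared.

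(ii) By Lemma \ref{lem:formula}, $\fh^1_x$ and $\fj_x$ are stable under left and right multiplication by the $1_k$. We also have
\begin{equation}\label{eq:shift}
1_k\,\fa_{x+tv,s}\,1_l=1_k\,\fa_{x,s-t\langle k-l,v\rangle}\,1_l .
\end{equation}
This gives the statements on the variation with $t$. Block Gaussian elimination in the ring $\fh_x^1$ gives the product decomposition of $1+\fh_x^1$. The factors of an element of $G$ lie in $G$, by uniqueness of the decomposition in the big cell. Finally, if $u\in H_x\cap U$, then $u\in H_{a^nx}$ for $n\geq 0$, so $\theta_x(u)=\theta_{a^nx}(u)=\theta_x(a^{-n}ua^n)$. This equals $1$ for large $n$. The argument for $U^-$ is the same.

(iii) The hypothesis and \eqref{eq:shift} give $\fa_{x,s}\cap A^\pm=\fa_{x,s+}\cap A^\pm$ for $s\in\delta\Z$. Hence $\fj_x\cap A^\pm=\fh_x^1\cap A^\pm$ by Lemma \ref{lem:formula}. Write $g\in\fj_x^\times$ as $g_0+g_1$, with $g_0\in\fj_x\cap A^0$ and $g_1\in\fj_x\cap(A^+\oplus A^-)\subseteq\fa_{x,0+}$. Then $g_0$ is a unit of $\fj_x$, and $g_0^{-1}g_1\in\fj_x\cap(A^+\oplus A^-)\subseteq\fh^1_x$. So $g\in g_0(1+\fh_x^1)$. As $g_0$ normalizes $1+\fh_x^1\cap A^\pm$, we conclude as in (ii).
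\end{proof}

The order $\fa_{x,0}$ is constant on a cell, so a cell of $X_\beta$ lies in a single facet of the building of $G_\beta$. The apartments of $X_\beta$ are therefore unions of cells.

\section{Coefficient systems}\label{sec:coeff}

\subsection{} For a cell $\sigma\subseteq X_\beta$, let $e_\sigma\in\Hk_{R_0}(G)$ be the idempotent of $(H_\sigma,\theta_\sigma)$. It projects a representation onto its $\theta_\sigma$-isotypic space. For an arbitrary cell $\sigma$ of $X$, put
\[
\Sy_\sigma=\{\,ge_{\sigma'}g^{-1}: g\in G,\ \sigma'\subseteq X_\beta,\ g\sigma'=\sigma\,\}.
\]
This set is finite, since $G_\beta$ has finitely many orbits on the cells of $X_\beta$ and the stabilizer of $\sigma$ is compact modulo the center. It is empty unless $\sigma\subseteq G\cdot X_\beta$.

\begin{lem}\label{lem:e}
Let $\sigma\subseteq X_\beta$ be a cell.
\begin{enumerate}[label=\rm(\roman*)]
\item If $\sigma\leq\tau\subseteq X_\beta$, then $e_\sigma e_\tau=e_\tau e_\sigma=e_\tau$.
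\item If $\upsilon\subseteq X_\beta$, then $e_\upsilon e_\sigma=e_\upsilon e_{\sigma\cdot\upsilon}$ and $e_\sigma e_\upsilon=e_{\sigma\cdot\upsilon}e_\upsilon$.
\item Let $\upsilon$ be any cell and let $f\in\Sy_\upsilon$ satisfy $e_\sigma f\neq0$ or $fe_\sigma\neq0$. Then there are $k\in K_\sigma$ and $\upsilon'\subseteq X_\beta$ with $\upsilon=k\upsilon'$ and $f=ke_{\upsilon'}k^{-1}$. If $\upsilon=\sigma$, then $f=e_\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from Lemma \ref{lem:groups}(i) and (T3).

For (ii), put $\tau=\sigma\cdot\upsilon$. Apply Lemma \ref{lem:groups}(ii) to the line from a rational point of $\sigma$ to a rational point of $\upsilon$, in an apartment of $X_\beta$. It gives $H_\tau\cap U\subseteq H_\upsilon$ and $(H_\tau\cap M)(H_\tau\cap U^-)\subseteq H_\sigma\subseteq H_\tau$. Hence $H_\tau=(H_\tau\cap H_\upsilon)H_\sigma$. If $e'$ is the idempotent of the common restriction of $\theta_\tau$ and $\theta_\upsilon$ to $H_\tau\cap H_\upsilon$, then $e_\tau=e'e_\sigma=e_\sigma e'$ and $e_\upsilon e'=e'e_\upsilon=e_\upsilon$. Both identities follow.

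For (iii), write $f=ge_{\upsilon_1}g^{-1}$ with $\upsilon=g\upsilon_1$. Either hypothesis says that the two characters agree on the intersection of their domains. By (T3), $g=kbk_1$ with $k\in K_\sigma$, $b\in G_\beta$ and $k_1\in K_{\upsilon_1}$, and we take $\upsilon'=b\upsilon_1$. If $\upsilon=\sigma$, then $\upsilon'=k^{-1}\sigma=\sigma$ and $f=ke_\sigma k^{-1}=e_\sigma$.
\end{proof}

\subsection{} By Lemma \ref{lem:e}(iii), distinct elements of $\Sy_\sigma$ are orthogonal. Hence
\[
\eps_\sigma=\sum_{e\in\Sy_\sigma}e
\]
is an idempotent. It is supported in $G_\sigma^0$, and $\eps_{g\sigma}=g\eps_\sigma g^{-1}$ for $g\in G$.

\begin{prop}\label{prop:eps}
If $\sigma\leq\tau$, then $\eps_\sigma\eps_\tau=\eps_\tau\eps_\sigma=\eps_\tau$. For any two cells $\sigma$ and $\upsilon$,
\begin{equation}\label{eq:key}
\eps_\upsilon\eps_\sigma=\eps_\upsilon\eps_{\sigma\cdot\upsilon},\qquad \eps_\sigma\eps_\upsilon=\eps_{\sigma\cdot\upsilon}\eps_\upsilon .
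\end{equation}
\end{prop}

\begin{proof}
Let $\sigma\leq\tau$ and $f\in\Sy_\tau$. Since $X_\beta$ is closed, Lemma \ref{lem:e}(i) provides $e\in\Sy_\sigma$ with $ef=fe=f$. Hence $\eps_\sigma f=f\eps_\sigma=f$, and we sum over $f$.

Now put $\tau=\sigma\cdot\upsilon$, and let $e\in\Sy_\sigma$ and $f\in\Sy_\upsilon$. We claim that $fe\,\eps_\tau=fe$. We may assume that $fe\neq0$. By Lemma \ref{lem:e}(iii), after conjugating by an element of $G$ we may assume that $\sigma,\upsilon\subseteq X_\beta$, $e=e_\sigma$ and $f=e_\upsilon$. Then $fe=e_\upsilon e_\tau$ by Lemma \ref{lem:e}(ii), and $e_\tau\eps_\tau=e_\tau$. This proves the claim. Summing over $e$ and $f$ gives $\eps_\upsilon\eps_\sigma=\eps_\upsilon\eps_\sigma\eps_\tau=\eps_\upsilon\eps_\tau$. The other identity is symmetric.
\end{proof}

\subsection{} Let $\V\in\Rep_R(G)$. By Proposition \ref{prop:eps}, $\sigma\mapsto\eps_\sigma\V$ is an equivariant coefficient system whose transition maps are inclusions. Let $C_q(\V)$ be its module of oriented $q$-chains. It is spanned by the symbols $[\sigma,w]$, where $\sigma$ is an oriented $q$-cell and $w\in\eps_\sigma\V$; these are linear in $w$ and change sign with the orientation. The group acts by $g[\sigma,w]=[g\sigma,gw]$. The cellular boundary and the augmentation $[\sigma,w]\mapsto w$ on vertices give a complex of smooth representations
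\begin{equation}\label{eq:complex}
\cdots\longrightarrow C_1(\V)\longrightarrow C_0(\V)\longrightarrow\V(\theta)\longrightarrow0,\qquad \V(\theta)=\sum_\sigma\eps_\sigma\V .
\end{equation}
Here $\V(\theta)$ is the subrepresentation generated by the isotypic spaces of the transfers of $\theta$. Since $G^0_\sigma$ fixes $\sigma$ pointwise,
\begin{equation}\label{eq:action}
f[\sigma,w]=[\sigma,fw]\qquad\text{for every $f\in\Hk_R(G)$ supported in $G_\sigma^0$.}
\end{equation}

\subsection{Relation to the Broussous--Schneider coefficient systems} Suppose that $G=\GL_N(F)$ and that $E$ is a field. Then $X_\beta$ is the building $X_E$ of $G_\beta$, and $X[E]=G\cdot X_E$ is triangulated by the translates of the simplices of $X_E$. Let $\Delta$ be an open simplex of $X_E$, with hereditary $\fo_E$-order $\fB$. For $x\in \Delta$, the order $\fa_{x,0}$ is the associated $\fo_F$-order $\fA=\fA(\fB)$. We write $U(\fA)$ and $U^1(\fA)$ for its groups of units and of $1$-units. Let $\eta(\fA)$ be the representation of $U^1(\fA)$ induced from the Heisenberg representation of the transfer of $\theta$ to the lattice chain of $\fB$. The coefficient system $\mathcal C$ of \cite{BS} is given by
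\[
\V[g\Delta]=g\sum_{u\in U(\fA)}u\,\V^{\eta(\fA)} .
\]
The isotypic space is the image of the central idempotent of $\eta(\fA)$, which is defined over $R_0$.

\begin{lem}\label{lem:BS}
We have $\eps_\sigma\V=\V[\Delta]$ for every cell $\sigma\subseteq \Delta$. Subdivision defines a quasi-isomorphism $C_\bullet^{\rm or}(X[E],\mathcal C)\to C_\bullet(\V)$ compatible with the augmentations.
\end{lem}

\begin{proof}
Suppose that $g\in G$ maps a point of an open simplex $\Delta'$ of $X_E$ into $\Delta$. Then $g$ conjugates $\fA(\fB')$ to $\fA(\fB)$. By \cite[(I.3.1), (I.3.4)]{BS}, this implies that $g=ub$ with $u\in U(\fA)$, $b\in G_\beta$ and $b\Delta'=\Delta$. As $u$ fixes $\Delta$ pointwise, two things follow. The open simplices of $X[E]$ form a partition of it into unions of cells, and $\Sy_\sigma$ is the $U(\fA)$-orbit of $e_\sigma$.

The group $J^1_\sigma=K_\sigma\cap U^1(\fA)$ has a unique irreducible representation containing $\theta_\sigma$ (see \cite[\S\,2]{KS}). By \eqref{eq:K} it induces irreducibly to $U^1(\fA)$. So $U^1(\fA)$ has a unique irreducible representation $\eta_\sigma$ containing $\theta_\sigma$, and the central idempotent of $\eta_\sigma$ is the sum of the distinct $U^1(\fA)$-conjugates of $e_\sigma$. If $\sigma_0\subseteq \Delta$ is the cell of the lattice chain of $\fB$, then $e_\sigma e_{\sigma_0}\neq0$ by (T3). Hence $\eta_\sigma=\eta_{\sigma_0}=\eta(\fA)$, and $\eps_\sigma\V=\V[\Delta]$.

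Finally, filter both complexes by the skeleta of $X[E]$. On the graded piece of a simplex $\Delta$ the coefficients are constant, and subdivision induces an isomorphism on $H_*(\overline \Delta,\partial \Delta;\V[\Delta])$.
\end{proof}

\section{Acyclicity}\label{sec:acyclic}

\subsection{} Fix a cell $\upsilon$. Given a cell $\sigma$, choose an apartment of $X$ containing $\sigma$ and $\upsilon$. Let $W(\sigma)$ be the set of its walls that do not contain $\sigma$ and do not have $\upsilon$ strictly on the same side as $\sigma$. These walls meet any segment from $\sigma$ to $\upsilon$, so there are finitely many of them. Their number $\hgt(\sigma)$ does not depend on the apartment, since two choices differ by an element of $G$ fixing both cells. In particular $\hgt$ is invariant under $G_\upsilon^0$. For a cell $\tau$, put
\[
I(\tau)=\{\sigma:\sigma\cdot\upsilon=\tau\}.
\]
This is a set of faces of $\tau$, and $I(\upsilon)$ is the set of all faces of $\upsilon$.

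\begin{lem}\label{lem:geom}
\begin{enumerate}[label=\rm(\roman*)]
\item If $\varphi\leq\sigma$, then $\hgt(\varphi)\leq\hgt(\sigma)$, with equality if and only if $\varphi\cdot\upsilon=\sigma\cdot\upsilon$. The function $\hgt$ is constant on each $I(\tau)$ and vanishes exactly on $I(\upsilon)$.
\item If $\tau\neq\upsilon$ and $I(\tau)\neq\emptyset$, the faces of $\tau$ that are not in $I(\tau)$ form a subcomplex $\tau^-$ which is a deformation retract of $\overline\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The set $W(\sigma)$ consists of the walls relative to which $\sigma\cdot\upsilon$ and $\upsilon$ have different positions, and relative to these walls $\sigma\cdot\upsilon$ has the position of $\sigma$. If $\varphi\leq\sigma$, a wall that does not contain $\varphi$ has $\varphi$ and $\sigma$ on the same side. So $W(\varphi)\subseteq W(\sigma)$, and the assertions follow.

(ii) In an apartment, a point $y\in\upsilon$ lies in the affine span of $\tau$ but not in $\tau$. In this span, define $\overline\tau$ by affine inequalities $\ell_j\geq0$, one for each face of codimension one. A face $\sigma$ belongs to $I(\tau)$ if and only if $\ell_j(y)>0$ for every $j$ such that $\ell_j$ vanishes on $\sigma$. Thus $\tau^-$ is the union of the closed faces $\ell_j=0$ for $j$ in the non-empty set $J=\{j:\ell_j(y)\leq0\}$.

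Moving $y$ slightly away from a point of $\tau$ gives a point $y'$ with $\ell_j(y')<0$ for $j\in J$ and $\ell_j(y')>0$ otherwise. The segment from $x\in\overline\tau$ to $y'$ stays in $\overline\tau$ until it meets $\tau^-$, at the time $\min_{j\in J}\ell_j(x)/(\ell_j(x)-\ell_j(y'))$. This time is continuous in $x$ and zero on $\tau^-$, so sliding along these segments is the required retraction.
\end{proof}

\subsection{} We first check exactness after applying one idempotent.

\begin{prop}\label{prop:local}
For every cell $\upsilon$, the augmented complex $\eps_\upsilon C_\bullet(\V)\to\eps_\upsilon\V\to0$ is exact.
\end{prop}

\begin{proof}
Filter $C_\bullet(\V)$ by the spans of the $[\sigma,w]$ with $\hgt(\sigma)\leq n$. By Lemma \ref{lem:geom}(i), these are $G_\upsilon^0$-stable subcomplexes, and the boundary map of the $n$-th graded piece $Q_n$ only links cells in the same set $I(\tau)$.

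Let $Q_n'\subseteq Q_n$ be spanned by the $[\sigma,w]$ with $w\in\eps_{\sigma\cdot\upsilon}\V$. It is a $G_\upsilon^0$-stable subcomplex. For $w\in\eps_\sigma\V$ and $\tau=\sigma\cdot\upsilon$, formulas \eqref{eq:action} and \eqref{eq:key} give
\[
\eps_\upsilon[\sigma,w-\eps_\tau w]=\eps_\upsilon(\eps_\sigma-\eps_\tau)[\sigma,w]=0 .
\]
Hence $\eps_\upsilon Q_n=\eps_\upsilon Q'_n$, and this is a direct summand of the complex $Q_n'$.

For $n>0$, the complex $Q_n'$ is a direct sum of relative cellular complexes $C_\bullet(\overline\tau,\tau^-;\eps_\tau\V)$ with constant coefficients. It is exact by Lemma \ref{lem:geom}(ii). For $n=0$ we get $Q_0'=C_\bullet(\overline\upsilon;\eps_\upsilon\V)$. The idempotent $\eps_\upsilon$ acts on it as the identity, and it resolves $\eps_\upsilon\V$ through the augmentation. The filtration is exhaustive, so the proposition follows.
\end{proof}

\subsection{} For a finite convex subcomplex $\Sigma$ of $X$, put $u_\Sigma=\sum_{\sigma\subseteq\Sigma}(-1)^{\dim\sigma}\eps_\sigma$.

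\begin{lem}\label{lem:serre}
Every finite set of cells is contained in such a $\Sigma$, and $u_\Sigma\eps_\upsilon=\eps_\upsilon u_\Sigma=\eps_\upsilon$ for $\upsilon\subseteq\Sigma$. The class of representations $\W$ with $\W=\W(\theta)$ is closed under subquotients.
\end{lem}

\begin{proof}
Let $K$ be a compact open subgroup fixing the given cells pointwise. Its fixed set $\Sigma$ is a convex union of closed cells. If $\Sigma$ were unbounded it would contain a ray, and the open subgroup $K$ would lie in a proper parabolic subgroup, which is impossible.

For any finite convex $\Sigma$ and $\upsilon\subseteq\Sigma$, the cells of $\Sigma$ are partitioned by the sets $I(\tau)$ with $\tau\subseteq\Sigma$. By \eqref{eq:key},
\[
\eps_\upsilon u_\Sigma=\sum_{\tau\subseteq\Sigma}\eps_\upsilon\eps_\tau\sum_{\sigma\in I(\tau)}(-1)^{\dim\sigma}.
\]
The inner sum is $1$ for $\tau=\upsilon$, and $0$ otherwise by Lemma \ref{lem:geom}(ii). So $\eps_\upsilon u_\Sigma=\eps_\upsilon$, and in the same way $u_\Sigma\eps_\upsilon=\eps_\upsilon$.

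If $\W=\W(\theta)$, each $w\in\W$ therefore satisfies $w=u_\Sigma w$ for all large $\Sigma$. This gives stability under subrepresentations. Stability under quotients is clear.
\end{proof}

\begin{thm}\label{thm:acyclic}
For every $\V\in\Rep_R(G)$, the complex \eqref{eq:complex} is exact.
\end{thm}

\begin{proof}
By \eqref{eq:action}, every term $\W$ of the complex satisfies $\W=\W(\theta)$. By Lemma \ref{lem:serre}, so does every homology group. But the homology is killed by all the $\eps_\upsilon$, by Proposition \ref{prop:local}, and so it is zero.
\end{proof}

\subsection{} It remains to identify $\V(\theta)$. We use \cite[Theorem 1.1]{HKSS}, which states that $\Rep_R(G)=\prod_\ft\Rep_R(\ft)$, where $\Rep_R(\ft)$ consists of the representations whose irreducible subquotients all have endo-parameter $\ft$. This decomposition comes by base change from the one over $R_0$, where the factors are indecomposable.

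\begin{prop}\label{prop:endo}
If $\ft$ is the endo-parameter of $\theta$, then $\V(\theta)=\V_\ft$. The projection of $w\in\V$ on $\V_\ft$ is $u_\Sigma w$, for all sufficiently large $\Sigma$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:serre}, each $u_\Sigma$ is an idempotent. If $\Sigma$ meets every orbit of cells, the complex representations with $\W=\W(\theta)$ are those generated by $u_\Sigma\W$. They form a category closed under subquotients, which is therefore a finite product of Bernstein blocks \cite[\S\,3]{BK98}. Let $z$ be the corresponding idempotent of the Bernstein center, so that $z\eps_\sigma=\eps_\sigma$ for all $\sigma$.

For $f\in\Hk_\C(G)$ and large $\Sigma$ we have $zf=u_\Sigma zf=u_\Sigma f$. Hence $z$ preserves $\Hk_{R_0}(G)$ and defines a non-zero idempotent in the center of $\Rep_{R_0}(G)$. It acts on any $\V$ by $zw=u_\Sigma w$ for large $\Sigma$, and so $z\V=\V(\theta)$. Every irreducible subquotient of $\V(\theta)$ contains a transfer of $\theta$ by Lemma \ref{lem:serre}, and thus has endo-parameter $\ft$. So $z$ cuts out a non-zero direct factor of $\Rep_{R_0}(\ft)$, which must be the whole of it.
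\end{proof}

\section{Length and Bernstein blocks}\label{sec:length}

\subsection{}\label{ss:levi} Let $\sigma\subseteq X_\beta$ be a cell of dimension $d$. Choose an apartment $\Ap$ of $X_\beta$ containing it, with torus $S$, and let $\mathbb E\subseteq\Ap$ be the affine span of $\sigma$. The cocharacters of $S$ that translate $\mathbb E$ into itself generate a subtorus $S_\sigma$. Choose $v\in X_*(S_\sigma)$ outside the kernels of the non-zero weights of $S_\sigma$ on $A$, and let $M$, $U$ and $a$ be as in \S\,\ref{ss:lines}. Then $M$ is the centralizer of $S_\sigma$, so $\rk M\geq d$. Moreover, Lemma \ref{lem:groups}(iii) applies to every $d$-cell of $\mathbb E$.

\begin{prop}\label{prop:jacquet}
Let $\V\in\Rep_R(G)$ be such that $\eps_\rho\V=0$ for all cells $\rho$ of dimension greater than $d$. Then the natural map $e_\sigma\V\to\V_U$ is injective.
\end{prop}

\begin{proof}
We may assume that $d>0$, since otherwise $U$ is trivial.

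\emph{Crossing one wall.} Let $\tau\subseteq\mathbb E$ be a $d$-cell sharing a $(d-1)$-face $\varphi$ with $\sigma$, with $v$ pointing from $\sigma$ to $\tau$ across $\varphi$. We show that $e_\tau$ is injective on $e_\sigma\V$. Let $w\in e_\sigma\V$ satisfy $e_\tau w=0$. By Lemma \ref{lem:groups}(ii), applied to a rational line through $\varphi$, the vector $e_\tau w$ is the average of the $uw$ over $u\in H_\tau\cap U$. We claim that for such $u$
\begin{equation}\label{eq:claim}
e_\sigma uw=0\quad\text{unless }u\in H_\sigma .
\end{equation}
Since $H_\sigma\cap U$ fixes $w$, the claim gives $0=e_\sigma e_\tau w=[H_\tau\cap U:H_\sigma\cap U]^{-1}w$, and so $w=0$.

To prove \eqref{eq:claim}, put $f=u^{-1}e_\sigma u\in\Sy_{u^{-1}\sigma}$ and suppose that $fw\neq0$. By Lemma \ref{lem:e}(iii), there are $k\in K_\sigma$ and a $d$-cell $\sigma'\subseteq X_\beta$ such that $u^{-1}\sigma=k\sigma'$ and $f=ke_{\sigma'}k^{-1}$. Changing $k$ by an element of $G_\beta\cap G_\sigma^0$, we may assume by (T1) that $\sigma'\subseteq\Ap$. As $k^{-1}w\in e_\sigma\V$, Lemma \ref{lem:e}(ii) gives
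\[
0\neq e_{\sigma'}k^{-1}w=e_{\sigma'}e_{\sigma\cdot\sigma'}k^{-1}w .
\]
The hypothesis on $\V$ forces $\sigma\cdot\sigma'=\sigma$, and so $\sigma'\subseteq\mathbb E$. Both $u$ and $k$ fix $\varphi$, so $\varphi$ is a face of $\sigma'$. Hence $\sigma'$ is $\sigma$ or $\tau$.

Suppose that $\sigma'=\tau$. By Lemma \ref{lem:groups}(ii) and (iii), we can write $k=hm$ with $h\in H_\sigma$ and $m\in K_\sigma\cap M=K_\tau\cap M$. Then $fw=he_\tau h^{-1}w=\theta_\sigma(h)^{-1}he_\tau w=0$, a contradiction. So $\sigma'=\sigma$ and $f=e_\sigma$. Thus $u$ normalizes $\theta_\sigma$ and fixes the barycenter of $\sigma$. It lies in a compact subgroup, hence in $G_\sigma^0$, hence in $K_\sigma$ by \eqref{eq:K}. Since $K_\sigma\cap U=H_\sigma\cap U$ by Lemma \ref{lem:groups}(iii), the claim is proved.

\emph{Going to infinity.} Let $w\in e_\sigma\V$ have image zero in $\V_U$. Its average over some compact open subgroup of $U$ is then zero. For large $n$ this subgroup lies in $H_{a^n\sigma}\cap U=a^n(H_\sigma\cap U)a^{-n}$, where $\theta_{a^n\sigma}$ is trivial. So $e_{a^n\sigma}w=0$.

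For generic $x\in\sigma$, the segment from $x$ to $a^nx$ passes through $d$-cells $\sigma=\sigma_0,\dots,\sigma_l=a^n\sigma$ of $\mathbb E$, where $\sigma_{i-1}$ and $\sigma_i$ are separated by a $(d-1)$-cell $\varphi_i$. We have $\varphi_i\cdot\sigma_l=\sigma_i$, and Lemma \ref{lem:e} gives
\[
e_{\sigma_l}e_{\sigma_{i-1}}=e_{\sigma_l}e_{\varphi_i}e_{\sigma_{i-1}}=e_{\sigma_l}e_{\sigma_i}e_{\sigma_{i-1}} .
\]
Therefore $e_{\sigma_l}e_{\sigma_{l-1}}\cdots e_{\sigma_1}w=e_{\sigma_l}w=0$. The first step applies at each crossing, so $w=0$.
\end{proof}

\subsection{} In this paragraph $R=\C$. The idempotent $\eps_\sigma$ is central in $\Hk_\C(G^0_\sigma)$, so it acts by $0$ or $1$ on each irreducible representation of $G_\sigma^0$.

\begin{prop}\label{prop:block}
Let $\V$ and $\W$ be irreducible representations of $G$. Suppose that, for some cell $\sigma$, both contain an irreducible representation $\xi$ of $G_\sigma^0$ on which $\eps_\sigma$ acts by $1$. Then $\V$ and $\W$ lie in the same Bernstein block.
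\end{prop}

\begin{proof}
Choose $(\sigma,\xi)$ with $d=\dim\sigma$ maximal, and let $e_\xi$ be the central idempotent of $\xi$. If $\sigma<\rho$, then $\eps_\rho\xi$ is a representation of $G_\rho^0$ contained in both $\V$ and $\W$, so it is zero. For an arbitrary cell $\rho$, formula \eqref{eq:key} gives $\eps_\rho e_\xi=\eps_\rho\eps_{\sigma\cdot\rho}e_\xi$. Hence
\begin{equation}\label{eq:cusp}
\eps_\rho e_\xi=0\quad\text{unless }\sigma\cdot\rho=\sigma .
\end{equation}
In particular $\eps_\rho ge_\xi=0$ for all $g\in G$ when $\dim\rho>d$. So $\V$ and $\W$ satisfy the hypothesis of Proposition \ref{prop:jacquet}.

After conjugation we may assume that $\sigma\subseteq X_\beta$ and $e_\sigma\xi\neq0$. Let $\lambda$ be an irreducible $K_\sigma$-subspace of $e_\sigma\xi$. By \eqref{eq:K}, $\xi=\Ind_{K_\sigma}^{G_\sigma^0}\lambda$. With the notation of \S\,\ref{ss:levi}, put $K_M=K_\sigma\cap M$. By Lemma \ref{lem:groups}(iii), the restriction $\lambda_M$ of $\lambda$ to $K_M$ is irreducible. By Proposition \ref{prop:jacquet}, it occurs in $\V_U$ and in $\W_U$.

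Let ${}^\circ M$ be the subgroup of $M$ generated by its compact subgroups. We claim that any $m\in{}^\circ M$ that intertwines $\lambda_M$ lies in $K_M$. The group $K_\sigma\cap mK_\sigma m^{-1}$ is the product of its intersections with $U$, $M$ and $U^-$, and both $\lambda$ and its conjugate are trivial on the unipotent factors. So $m$ intertwines $\lambda$, and hence $\xi$. Therefore
\[
0\neq e_\xi me_\xi=e_\xi m\,\eps_{m^{-1}\sigma}e_\xi,
\]
and $\sigma\cdot m^{-1}\sigma=\sigma$ by \eqref{eq:cusp}.

Consider the union of the apartments of $X$ whose tori contain $S_\sigma$. It contains $\sigma$, and it is the product of the reduced building of $M$ with an affine space on which ${}^\circ M$ acts trivially. Choose such an apartment containing $\sigma$ and $m^{-1}\sigma$. The span of $\sigma$ in it is $\mathbb E$, so $m^{-1}\sigma\subseteq\mathbb E$. As $\mathbb E$ projects to a single point of the reduced building of $M$, the element $m$ fixes $\sigma$ pointwise. Stabilizers of points in ${}^\circ M$ are compact, so $m\in G_\sigma^0$. Then $m\in K_\sigma$ by \eqref{eq:K}, and the claim follows.

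By the usual intertwining criterion (as in \cite[\S\,11.4]{BH}), $\cInd_{K_M}^{{}^\circ M}\lambda_M$ is irreducible, with compactly supported coefficients. It occurs in the restriction to ${}^\circ M$ of every irreducible representation of $M$ containing $\lambda_M$. These representations are therefore supercuspidal, and are unramified twists of one another \cite{Ber}. Each of $\V_U$ and $\W_U$ has one of them as a subquotient, so $\V$ and $\W$ have the same inertial support.
\end{proof}

\subsection{} We can now prove the theorem of the introduction.

\begin{thm}\label{thm:main}
Let $\theta$ be a semisimple character of $G$ with endo-parameter $\ft$, and let $\V\in\Rep_R(G)$.
\begin{enumerate}[label=\rm(\roman*)]
\item The complex $C_\bullet(\V)$ is a resolution of $\V_\ft$.
\item If $C_q(\V)\neq0$, then $\V_U\neq0$ for some parabolic subgroup $MU$ with $\rk M\geq q$.
\item Let $R=\C$ and let $\V=\V_\ft\neq0$ lie in $\Rep^\fs(G)$, where $\fs=[M_0,\pi]$. Then $C_\bullet(\V)$ is a complex in $\Rep^\fs(G)$ of length exactly $\rk M_0$. If $\V$ has central character $\chi$, it is a projective resolution in $\Rep_\chi(G)$. If $\V$ is irreducible, no projective resolution of $\V$ in $\Rep_\chi(G)$ is shorter.
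\end{enumerate}
\end{thm}

\begin{proof}
Part (i) combines Theorem \ref{thm:acyclic} and Proposition \ref{prop:endo}. For (ii), let $d\geq q$ be the largest dimension of a cell $\rho$ with $\eps_\rho\V\neq0$. Then $e_\sigma\V\neq0$ for some $d$-cell $\sigma\subseteq X_\beta$, and we apply Proposition \ref{prop:jacquet}.

We turn to (iii). The representation $C_q(\V)$ is a quotient of a direct sum of representations $\cInd_{G_\sigma^0}^G\xi$, with $\xi\subseteq\eps_\sigma\V$ irreducible. Each such $\xi$ occurs in an irreducible subquotient of $\V$. By Proposition \ref{prop:block}, every irreducible quotient of $\cInd_{G_\sigma^0}^G\xi$ then lies in $\Rep^\fs(G)$. This induced representation is finitely generated, so its components in the other blocks are zero. Hence $C_q(\V)\in\Rep^\fs(G)$.

The representation $C_q(\V)$ is also a finite direct sum of representations compactly induced from stabilizers of cells. These subgroups are open and compact modulo the center, which gives projectivity in $\Rep_\chi(G)$.

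If $\V_U\neq0$, then $M$ contains a conjugate of $M_0$, so $\rk M\leq\rk M_0$. By (ii), the length is at most $\rk M_0$. By the duality theorem of Schneider and Stuhler \cite[\S\,III.3]{SS97}, an irreducible representation in $\Rep^\fs(G)$ with central character $\chi$ has a non-zero $\mathrm{Ext}$ group in degree $\rk M_0$ in $\Rep_\chi(G)$. So it has no projective resolution of smaller length, and its complex is non-zero in degree $\rk M_0$. Since $C_q$ is an exact functor and $\V$ has an irreducible subquotient, the same holds for the complex of $\V$.
\end{proof}

\begin{cor}\label{cor:BS}
Let $G=\GL_N(F)$ and let $\theta$ be a simple character. The Broussous--Schneider complex $C_\bullet^{\rm or}(X[E],\mathcal C)\to\V$ is a resolution of every smooth $R$-representation $\V$ generated by the isotypic spaces of the transfers of $\theta$. In particular, it resolves every smooth complex representation, admissible or not, in the Bernstein block of a simple type containing $\theta$.
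\end{cor}

\begin{proof}
Apply Theorem \ref{thm:acyclic} and Lemma \ref{lem:BS}. A representation in the block of a simple type $(J,\lambda)$ is generated by its $\lambda$-isotypic vectors, and these are $\theta$-isotypic.
\end{proof}

In the last case the coefficient system is supported on the subcomplex $X[L]$ of \cite[Proposition VIII.2.6]{BS}, so the complex is the one considered in \cite{BS} and \cite{Nav}.

\begin{thebibliography}{99}

\bibitem{Ber} J.~Bernstein, \emph{Le ``centre'' de Bernstein} (r\'edig\'e par P.~Deligne), in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, Paris, 1984, 1--32.

\bibitem{BKV} R.~Bezrukavnikov, D.~Kazhdan and Y.~Varshavsky, \emph{On the depth $r$ Bernstein projector}, Selecta Math. 22 (2016).

\bibitem{BL} P.~Broussous and B.~Lemaire, \emph{Building of $\GL(m,D)$ and centralizers}, Transform. Groups 7 (2002), 15--50.

\bibitem{BS} P.~Broussous and P.~Schneider, \emph{Type theory and coefficient systems on the building}, Bull. Soc. Math. France 145 (2017); numbering as in arXiv:1402.2501.

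\bibitem{BrSt} P.~Broussous and S.~Stevens, \emph{Buildings of classical groups and centralizers of Lie algebra elements}, J. Lie Theory 19 (2009), 55--78.

\bibitem{BH} C.~J.~Bushnell and G.~Henniart, \emph{The local Langlands conjecture for $\GL(2)$}, Grundlehren 335, Springer, 2006.

\bibitem{BK93} C.~J.~Bushnell and P.~C.~Kutzko, \emph{The admissible dual of $\GL(N)$ via compact open subgroups}, Ann. of Math. Studies 129, Princeton, 1993.

\bibitem{BK98} C.~J.~Bushnell and P.~C.~Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. 77 (1998), 582--634.

\bibitem{Dat} J.-F.~Dat, \emph{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu 8 (2009), 261--333.

\bibitem{DF} J.-F.~Dat and J.~Fintzen, \emph{Parametrization and reduction to depth zero of $\overline{\Z}[\frac1p]$-blocks of tame $p$-adic groups}, arXiv:2602.12333.

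\bibitem{HKSS} D.~Helm, R.~Kurinczuk, D.~Skodlerack and S.~Stevens, \emph{Block decompositions for $p$-adic classical groups and their inner forms}, arXiv:2405.13713.

\bibitem{HL} R.~B.~Howlett and G.~I.~Lehrer, \emph{On Harish-Chandra induction and restriction for modules of Levi subgroups}, J. Algebra 165 (1994), 172--183.

\bibitem{JW} S.~Johnson and M.~H.~Weissman, \emph{Types and collapse for cuspidal representations of groups acting on trees}, arXiv:2607.27590.

\bibitem{KSS} R.~Kurinczuk, D.~Skodlerack and S.~Stevens, \emph{Endo-parameters for $p$-adic classical groups}, Invent. Math. 223 (2021); arXiv:1611.02667.

\bibitem{KS} R.~Kurinczuk and S.~Stevens, \emph{Cuspidal $\ell$-modular representations of $p$-adic classical groups}, J. Reine Angew. Math. 764 (2020); arXiv:1509.02212.

\bibitem{MS} R.~Meyer and M.~Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. 647 (2010), 115--150.

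\bibitem{Nav} J.~Navarro, \emph{Acyclicity of Broussous-Schneider coefficient systems}, arXiv preprint, April 2025.

\bibitem{SS93} P.~Schneider and U.~Stuhler, \emph{Resolutions for smooth representations of the general linear group over a local field}, J. Reine Angew. Math. 436 (1993), 19--32.

\bibitem{SS97} P.~Schneider and U.~Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997), 97--191.

\bibitem{Sk13} D.~Skodlerack, \emph{The centralizer of a classical group and Bruhat--Tits buildings}, Ann. Inst. Fourier 63 (2013).

\bibitem{Sk22} D.~Skodlerack, \emph{Semisimple characters for inner forms I: $\GL_m(D)$}, Algebr. Represent. Theory 25 (2022); arXiv:1703.04904.

\bibitem{Sk20} D.~Skodlerack, \emph{Semisimple characters for inner forms II: Quaternionic forms of $p$-adic classical groups ($p$ odd)}, Represent. Theory 24 (2020); arXiv:1801.00265.

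\bibitem{St05} S.~Stevens, \emph{Semisimple characters for $p$-adic classical groups}, Duke Math. J. 127 (2005), 123--173.

\end{thebibliography}

\end{document}
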